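\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=32mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tub}{I^{\mathrm{tube}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\intt}{int}
\DeclareMathOperator{\MI}{MI}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\begin{document}

\title[Isoperimetric inequalities for every volume]{Isoperimetric inequalities in convex bodies: round tubes are almost optimal for every volume}
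\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in every convex body of $\rr^{n+1}$, bounded or not, and for every volume up to half the total, the relative isoperimetric problem is solved by a ball, a round cylinder or a slab, up to a factor $c\log^{17}(n+1)$ with $c$ universal. This determines the whole isoperimetric profile up to a polylogarithmic factor, whereas the bounds on the Kannan--Lov\'asz--Simonovits conjecture determine it at half the volume. The same method shows that, up to such a factor, linear functions have the largest deviations among Lipschitz functions at every level of probability.
\end{abstract}

\subjclass[2020]{49Q20, 52A40, 52A23, 60E15}
\keywords{Isoperimetric profile, convex bodies, convex cylinders, log-concave measures}

\maketitle

\section{Introduction}

Let $C\subset\rr^{n+1}$ be a \emph{convex body}, by which we mean a closed convex set with interior points, bounded or not. The \emph{isoperimetric problem} asks for the least perimeter $I_C(v)$, measured in the interior of $C$, of a subset of volume $v$. Our aim is to determine the \emph{isoperimetric profile} $I_C$, for every $C$ and every $v$, up to a factor that grows only like a power of $\log n$.

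Ritor\'e and Vernadakis \cite{rv} described the two ends of the profile of a convex cylinder. Small isoperimetric regions in a prism are balls, large ones in $K\times\rr$ are slabs, and the profile of a cylindrically bounded body tends to the area of a flat cross-section. In the product of a compact manifold $M$ with $\rr^q$, large isoperimetric regions are products of $M$ with a ball \cite{rv2}. The Euclidean shapes that appear here are all \emph{tubes}, that is, sets of points within a given distance of an affine subspace. For intermediate volumes exact solutions are rarely known. Tubes solve the problem in the three-dimensional cube, by the recent preprint \cite{oa-torus}, but in a slab of $\rr^{10}$ they are beaten by unduloids \cite{pr}. Our main result, Theorem~\ref{thm:main}, says that they are never beaten by much. If $\tub_C(v)$ is the infimum of the relative perimeters of the sets $T\cap C$ of volume $v$, with $T$ a tube, then
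\begin{equation}\label{eq:main}
I_C(v)\le \tub_C(v)\le c\,\log^{17}(n+1)\,I_C(v),\qquad 0<v\le |C|/2,
\end{equation}
with a universal constant $c$. No regularity, symmetry or normalization of $C$ is assumed.

Two lines of earlier work bear on \eqref{eq:main}. For unbounded bodies, Leonardi, Ritor\'e and Vernadakis \cite{lrv} estimated the profile from both sides by the volume growth of balls, with a loss exponential in $n$. For bounded bodies and $v=|C|/2$, Kannan, Lov\'asz and Simonovits \cite{kls} conjectured that half-spaces are optimal up to a universal constant. Eldan's stochastic localization \cite{eldan} led, through \cite{lv,chen,kl22}, to Klartag's bound $c\sqrt{\log n}$ for this constant \cite{klartag}, which is the one we use. For smaller volumes, even the full conjecture gives by concavity only a lower bound linear in $v$, while $I_C(v)$ has order $v^{n/(n+1)}$ as $v\to0$. Better lower bounds are known in terms of the diameter \cite{kls,lv}, and for special bodies such as the $\ell_p$ balls \cite{sodin}. We know of no earlier two-sided estimate for all bodies and all volumes with a loss smaller than a power of $n$.

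The proof replaces a set of small perimeter by a probability density of small Fisher information, and cuts this density with partitions of unity. It has two ingredients. The first, Theorem~\ref{thm:lsi}, is a logarithmic Sobolev inequality with constant $c\log^3n$ for subgaussian log-concave measures. Bizeul \cite{bizeul} conjectured a dimension-free constant and obtained a power of $n$. The conjecture has been announced as a theorem in \cite{oa-lsi}, a preprint that we cite from memory and have not been able to check. The idea of predicting a gradient from a Gaussian observation comes from our recollection of that work. We do not use its result, and we give a complete proof of the weaker bound that we need. The second ingredient, Lemma~\ref{lem:split}, splits any log-concave measure into pieces that are log-concave and subgaussian at a prescribed scale. It rests on the optimality condition of rate distortion theory \cite{berger} and of maximum likelihood for mixtures \cite{lindsay}, and is in the spirit of Eldan's decompositions \cite{eldan2}.

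We apply the splitting at smaller and smaller scales, until a piece has many directions of large variance (Lemma~\ref{lem:descent}). We then replace the accumulated weight by a Gaussian weight of low rank (Lemma~\ref{lem:quad}), and this weight by a tube (Lemma~\ref{lem:tube}). The replacements increase the volume, and the directions of large variance are used to recover the loss. Our last result, Theorem~\ref{thm:conc}, compares the deviations of Lipschitz functions with those of linear functions at every level of probability. With a universal constant, this would follow from the infimum convolution conjecture of Lata{\l}a and Wojtaszczyk \cite{lw}.

Section~\ref{sec:prel} collects notation and the results that we quote. Section~\ref{sec:subg} deals with subgaussian measures, and Section~\ref{sec:profile} with the profile.

\section{Preliminaries}\label{sec:prel}

We put $N=n+1\ge2$ and $L=\max\{\log N,L_0\}$, where $L_0$ is a large universal constant. The letters $c,c_0,c_1,\dots$ denote positive universal constants that do not depend on $L_0$, and $c$ may change from line to line. We write $|E|$ for the volume of $E$, $P_C(E)$ for its perimeter in $\intt C$, and $m_C$ for Lebesgue measure restricted to $C$. The volumes $v$ are always finite. The following is a consequence of the concavity of the profile.

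\begin{lemma}[\cite{kuwert,milman,lrv}]\label{lem:mono}
For every convex body $C$, the function $I_C$ is non-decreasing in the range $0<v\le|C|/2$.
\end{lemma}

A \emph{tube} is a set $T_r=\{x:\dist(x,F)\le r\}$, where $F$ is an affine subspace of dimension between $0$ and $n$.

\begin{lemma}\label{lem:doubling}
Suppose that $0<|T_{2r}\cap C|\le e^{\delta}\,|T_r\cap C|<\infty$ for two tubes about the same subspace. Then $\tub_C(v)\le\delta v/r$ whenever $|T_{2r}\cap C|\le v<|C|$.
\end{lemma}

\begin{proof}
By the Brunn--Minkowski inequality, $t\mapsto\log|T_t\cap C|$ is concave. So its right derivative is at most $\delta/r$ for $t\ge 2r$. The function $t\mapsto P_C(T_t\cap C)$ is lower semicontinuous and, by the coarea formula, has $|T_t\cap C|$ as a primitive. It is therefore bounded by the right derivative of $|T_t\cap C|$. Now choose $t\ge2r$ with $|T_t\cap C|=v$.
\end{proof}

A \emph{log-concave measure} is one of the form $m=e^{-V}dx$, with $V:\rr^N\to(-\infty,+\infty]$ convex. It need not be finite. Linear images of log-concave random vectors are also called log-concave. For a probability measure $\rho=fm$, the entropy and the Fisher information are
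\[
D(\rho|m)=\int f\log f\,dm,\qquad J(\rho|m)=4\int|\nabla\sqrt f|^2\,dm=\int|\nabla\log f|^2\,d\rho .
\]
The probability measures $\rho,\mu,\nu$ below have finite second moments, and $W_2$ is the quadratic Wasserstein distance. If $X\sim\rho$ and $X'\sim\nu$ are optimally coupled, and the quantities involved are finite, displacement convexity of the entropy \cite{ov,ce,ags} gives
\begin{equation}\label{eq:hwi}
D(\rho|m)-D(\nu|m)\le\E\ip{\nabla\log f(X)}{X-X'}\le W_2(\rho,\nu)\sqrt{J(\rho|m)} .
\end{equation}

Let $w_y$ be smooth positive functions with $\int w_y(x)\,d\Xi(y)=1$ for all $x$, where $\Xi$ is a measure. The associated \emph{observation} of $X\sim\rho$ is the random variable $Y$ whose law given $X=x$ is $w_y(x)\,d\Xi(y)$. The law $\rho_y$ of $X$ given $Y=y$ is proportional to $w_y\rho$. The \emph{cost} of the observation is $\E|\nabla\log w_Y(X)|^2$. Writing $\MI$ for mutual information, we have
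\begin{equation}\label{eq:obs}
\begin{split}
\E\,D(\rho_Y|m)&=D(\rho|m)+\MI(X;Y),\\
\E\,J(\rho_Y|m)&=J(\rho|m)+\text{cost},\\
\E\,J(\rho_Y|w_Ym)&=J(\rho|m).
\end{split}
\end{equation}
In the second line the cross term vanishes because $\int\nabla w_y\,d\Xi=0$. The letter $G$ denotes a standard Gaussian vector independent of $X$. The observation $\phi(X)+G$ has cost $\E\|\nabla\phi(X)\|^2$, with the Hilbert--Schmidt norm. If $P$ is an orthogonal projection of rank $d\ge1$ and $G$ takes values in its range, then
\begin{equation}\label{eq:cap}
\MI(X;PX+sG)\le\frac d2\log\Big(1+\frac{\E|PX|^2}{ds^2}\Big),
\end{equation}
since Gaussians maximize entropy for a given second moment.

We call a probability measure on $C$ \emph{admissible} if it has bounded support and the square root of its density is Lipschitz on $C$. We identify it with its density. The next argument is due to Ledoux \cite{ledoux}.

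\begin{lemma}\label{lem:ledoux}
If $E\subset C$ has finite perimeter and $0<|E|<|C|$, there is an admissible $\rho$ with $|\{\rho>0\}|\le2|E|$ and $J(\rho|m_C)\le c\,P_C(E)^2/|E|^2$.
\end{lemma}

\begin{proof}
The Neumann heat semigroup $H_t$ of a convex set satisfies $\|\nabla H_tg\|_\infty\le\|g\|_\infty/\sqrt{2t}$; see \cite{ags2} for a version that needs no smoothness. By duality, $u=H_t1_E$ satisfies $\|u-1_E\|_1\le\sqrt{2t}\,P_C(E)$. Also $\int|\nabla u|^2\le|E|/(2t)$ by the spectral theorem. Choose $\sqrt{2t}=|E|/(8P_C(E))$. Then $u\ge3/4$ on at least half of $E$, and $|\{u>1/2\}|\le2|E|$. Take $\sqrt\rho$ proportional to $(u-1/2)_+$, cut off at a large distance.
\end{proof}

We need three facts from high-dimensional convexity. In the third one, the range of $t$ given in \cite[\S5]{kl22} has been made explicit by means of the first.

\begin{theorem}[\cite{klartag}, \cite{kl25}, \cite{eldan,kl22}, respectively]\label{thm:known}
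\mbox{}
\begin{enumerate}
\item A log-concave probability measure on $\rr^N$ with covariance at most the identity has Poincar\'e constant at most $cL$.
\item A log-concave probability density on $\rr^d$ with covariance at least $\kappa^2\,\mathrm{Id}$ is bounded by $(c/\kappa)^d$.
\item A centered log-concave vector in $\rr^N$ with identity covariance has the law of $\int_0^\infty A_t\,dB_t$, where $B_t$ is a Brownian motion and $A_t$ is an adapted process of symmetric matrices with $0\le A_t\le t^{-1}\mathrm{Id}$ and
\[
\mathbb P(\|A_t\|_{\mathrm{op}}\ge2)\le e^{-1/(ct)}\qquad\text{for }t\le1/(cL^2).
\]
\end{enumerate}
\end{theorem}

\section{Subgaussian log-concave measures}\label{sec:subg}

A probability measure $\mu$ is \emph{$a$-subgaussian} if there is a point $b$ such that $\int e^{\ip{\xi}{x-b}}d\mu\le e^{a^2|\xi|^2/2}$ for all $\xi$. Then $b$ is the barycenter and the covariance is at most $a^2\mathrm{Id}$. The variational formula for entropy gives
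\begin{equation}\label{eq:bar}
\Big|\int x\,d\nu-b\Big|^2\le2a^2D(\nu|\mu)\qquad\text{for all }\nu .
\end{equation}

\begin{theorem}\label{thm:lsi}
Let $\mu$ be an $a$-subgaussian log-concave probability measure on $\rr^N$. Then, for all $\nu$,
\[
D(\nu|\mu)\le cL^3a^2J(\nu|\mu),\qquad W_2^2(\nu,\mu)\le cL^3a^2D(\nu|\mu).
\]
\end{theorem}

\begin{proof}
The second inequality follows from the first \cite{ov,bgl}. The first passes to weak limits. So, after convolving with a small Gaussian and rescaling, we may assume that $\mu=e^{-V}dx$ is centered, that $a=1$, and that $V$ is smooth with bounded Hessian. Put $\eps=1/L$ and $\eta=\eps/1000$, and define
\[
\varphi(0)=0,\qquad\varphi'(x)=\min\{x,x^\eps,e\}.
\]
Then $\varphi$ is convex and $x-1\le\varphi(x)\le x\varphi'(x)$. Moreover $\varphi(sx)\ge s^2\varphi(x)$ for $s\le1$, and $\varphi'(sx)\ge s^\eps\varphi'(x)$ when $s\ge1$ and $sx\le N$.

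Let $\Lambda$ be the supremum of $\varphi(D)/J$, where $D=D(\nu|\mu)$ and $J=J(\nu|\mu)$. It is enough to show that $\Lambda\le cL^3$. Indeed, this gives $D\le cL^3J+1$, and the additive constant is removed by Rothaus' lemma \cite[\S5.1]{bgl} and Theorem~\ref{thm:known}(i).

We have $\int e^{|x|^2/4}d\mu\le\E\, e^{|G|^2/4}=2^{N/2}$, so $\int|x|^2d\nu\le4D+2N\log2$ and $W_2^2(\nu,\mu)\le8D+5N$. By \eqref{eq:hwi}, $D^2\le(8D+5N)J$. Hence $\Lambda$ is finite, and
\begin{equation}\label{eq:high}
\varphi(D)/J\le18e\qquad\text{if }D\ge N/2 .
\end{equation}

\emph{Step 1: an almost extremal measure.} By density, there is $\nu_0=f_0\mu$, with $f_0$ smooth, positive and constant outside a compact set, such that $0<\Lambda J\le(1+\eta)\varphi(D)$. Let $\nu_t=f_t\mu$ evolve by $\partial_tf=\Delta f-\ip{\nabla V}{\nabla f}$, with entropy $D_t$ and Fisher information $J_t$. Then $D_t$ decreases to $0$ and, by \cite[\S5.7]{bgl} and \cite{ov},
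\[
D_t'=-J_t,\qquad J_t'\le-2\int\|\nabla^2\log f_t\|^2d\nu_t,\qquad W_2(\nu_s,\nu_t)\le\int_s^t\sqrt{J_u}\,du .
\]
The function $J_t/\varphi(D_t)^{1+\eta}\ge\Lambda^{-1}\varphi(D_t)^{-\eta}$ tends to infinity, so it attains its minimum on $[0,\infty)$. We move the origin of time to a minimum point, and write $\nu,f,D,J$ for the objects at that time. We still have $\Lambda J\le(1+\eta)\varphi(D)$, and now also $-J'/J\le(1+\eta)\varphi'(D)J/\varphi(D)$. So if $X\sim\nu$, the field $\theta=J^{-1/2}\nabla\log f$ satisfies
\begin{equation}\label{eq:theta}
\E|\theta(X)|^2=1,\qquad 2\Lambda\,\E\|\nabla\theta(X)\|^2\le(1+\eta)^2\varphi'(D).
\end{equation}
By \eqref{eq:high} we may assume $2D\le N$.

\emph{Step 2: $\theta$ can be partly predicted.} Let $Y=\sqrt{2D}\,\theta(X)+G$, and put $\iota=\MI(X;Y)$, $\hat\theta=\E[\theta(X)|Y]$ and $\alpha^2=\E|\hat\theta|^2$. By \cite{gsv}, $2\iota$ is the integral over $\beta\in[0,2D]$ of the least mean square error in estimating $\theta(X)$ from $\sqrt\beta\,\theta(X)+G$. This error is at most $1$ and is non-increasing in $\beta$. Thus
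\[
(1-\alpha^2)D\le\iota\le D .
\]
Apply the definition of $\Lambda$ to the conditional laws $\nu_y$ and average. By Jensen's inequality, \eqref{eq:obs} and \eqref{eq:theta},
\[
\varphi(D+\iota)\le\Lambda J+2D\Lambda\,\E\|\nabla\theta(X)\|^2\le\varphi(D)+(1+4\eta)D\varphi'(D).
\]
On the other hand, if $\iota\ge D/2$, then
\[
\varphi(D+\iota)-\varphi(D)\ge\varphi'(D)\int_0^\iota\Big(1+\frac{\eps u}{2D}\Big)du\ge\varphi'(D)\Big(\iota+\frac{\eps D}{16}\Big).
\]
So $\iota\le(1-\eps/32)D$ in all cases, and therefore $\alpha^2\ge\eps/32$.

\emph{Step 3: the flow moves mass along $-\theta$.} Let $t=\eta D/J$, couple $X$ optimally with $X'\sim\nu_t$, and put $U=(X-X')/(t\sqrt J)$. Then $\E|U|^2\le1$. Since $D_t\ge(1-\eta)D$, we have $J_t\ge(1-\eta)^2\varphi(D)/\Lambda\ge(1-3\eta)J$. By \eqref{eq:hwi},
\[
tJ\,\E\ip{\theta(X)}{U}\ge D-D_t\ge tJ_t\ge(1-3\eta)\,tJ .
\]
Hence $\E|U-\theta(X)|^2\le6\eta\le\alpha^2/4$, and so $\E\ip{U}{\hat\theta}\ge\alpha^2/2$.

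Now $\MI(X';Y)\le\iota\le D$ and $D_t\le D$. So, by \eqref{eq:bar} and \eqref{eq:obs}, both $\E[X|Y]$ and $\E[X'|Y]$ have $L^2$ norm at most $2\sqrt D$. As $\hat\theta$ is a function of $Y$,
\[
\frac{\eta D}{\sqrt J}\,\frac{\alpha^2}2\le\E\ip{X-X'}{\hat\theta}\le4\alpha\sqrt D .
\]
Thus $D/J\le64/(\eta\alpha)^2\le cL^3$, and $\Lambda\le(1+\eta)\,eD/J\le cL^3$.
\end{proof}

To measure how far a random vector $X$ is from being centered and $a$-subgaussian, we define
\[
R_a(X)=\sup_Z\big\{\E|\E[X|Z]|^2-2a^2\MI(X;Z)\big\},
\]
where $Z$ runs over all random variables coupled with $X$. We also write $R_a(\rho)$ when $X\sim\rho$. This quantity is non-increasing in $a$, and lies between $|\E X|^2$ and $\E|X|^2$.

\begin{lemma}\label{lem:R}
\mbox{}
\begin{enumerate}
\item $R_a(X)=0$ if $X$ is centered and $a$-subgaussian.
\item $R_{2a}(X)\le2R_a(X')+2\,\E|X-X'|^2$ for any coupling of $X$ and $X'$.
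\item If $\rho_y$ is the law of $X$ given $Y=y$, then $\E R_a(\rho_Y)\le R_a(X)+2a^2\MI(X;Y)$.
\item $\E|PX|^2\le2R_a(X)+3a^2\rank P$ for every orthogonal projection $P$.
\item If $X$ is log-concave, $M=\E\,XX^T$ and $\kappa>0$, then
\[
R_{c_0L\kappa}(X)\le c\,\big(\kappa^2+\tr(M-\kappa^2\mathrm{Id})_+\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{eq:bar}. For (ii), take $Z$ conditionally independent of $X'$ given $X$, so that $\MI(X';Z)\le\MI(X;Z)$, and use $|x|^2\le2|x'|^2+2|x-x'|^2$. For (iii), choose an almost optimal $Z$ for each value of $Y$, test $R_a(X)$ with the pair $(Y,Z)$, and use the chain rule for information. The choice can be made measurably, because a fixed countable family of finite-valued observations suffices to compute $R_a$.

For (iv), let $d=\rank P$, $S=\E|PX|^2$ and $Z=PX+aG$. Then $\E|\E[X|Z]|^2\ge S-a^2d$. By \eqref{eq:cap} and $\log(1+x)\le(1+x)/2$, we have $2a^2\MI(X;Z)\le(S+a^2d)/2$.

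For (v), first let $X_0=\int_0^\infty A_t\,dB_t$ be as in Theorem~\ref{thm:known}(iii), and let $t_0=1/(cL^2)$. Define $X_0'$ by replacing $A_t$ with $0$ whenever $t\le t_0$ and $\|A_t\|_{\mathrm{op}}\ge2$. Its quadratic variation in each unit direction is at most $4t_0+1/t_0$, so $X_0'$ is centered and $cL$-subgaussian. Also
\[
\E|X_0-X_0'|^2\le N\int_0^{t_0}t^{-2}e^{-1/(ct)}dt=cNe^{-L^2}\le c .
\]
In general put $X_1=\min\{\mathrm{Id},\kappa M^{-1/2}\}X$, so that $\E|X-X_1|^2\le\tr(M-\kappa^2\mathrm{Id})_+$. We can write $X_1=b+SX_0$, with $X_0$ as above, $|b|\le\kappa$ and $\|S\|_{\mathrm{op}}\le\kappa$. Now apply (i) and (ii) with $X'=SX_0'$.
\end{proof}

We can now split a log-concave measure into subgaussian pieces, and bound the cost of doing so.

\begin{lemma}\label{lem:split}
Let $\mu$ be a log-concave probability measure and $a>0$. There are a probability measure $\Xi$ and smooth positive log-concave functions $w_y$, with $\int w_y\,d\Xi(y)=1$, such that $w_y\mu$ is an $a$-subgaussian probability measure for $\Xi$-almost every $y$. One of these measures, $\mu^*$, satisfies
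\[
D(\rho|\mu^*)+a^2\,\mathrm{cost}(\rho)\le c\,\Big(D(\rho|\mu)+\frac{R_{a/2}(\rho)+R_{a/2}(\mu)}{a^2}\Big)
\]
for every $\rho$, where $\mathrm{cost}(\rho)$ is the cost of the associated observation of $X\sim\rho$.
\end{lemma}

\begin{proof}
By scaling, let $a=1$. Put $p(x)=\int e^{-|x-y|^2/2}d\Xi(y)$, and maximize $\int\log p\,d\mu$ among measures $\Xi$ on $\rr^N$ of mass at most one. A maximizer exists by weak-$*$ compactness and Fatou's lemma, and it has mass one. The function $\Phi=\log p+|x|^2/2$ is convex, so
\[
w_y(x)=e^{-|x-y|^2/2}/p(x)=\exp\big(\ip xy-|y|^2/2-\Phi(x)\big)
\]
is log-concave. Varying $\Xi$ towards a Dirac mass gives $\int w_z\,d\mu\le1$ for every $z$. The $\Xi$-average of the left side is $1$, so equality holds $\Xi$-almost everywhere. At a point $y$ of equality,
\[
\int e^{\ip{\xi}{x-y}}w_y\,d\mu=e^{|\xi|^2/2}\int w_{y+\xi}\,d\mu\le e^{|\xi|^2/2},
\]
so $w_y\mu$ is $1$-subgaussian.

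Let $X\sim\rho$ and let $Y$ be the observation. Since $\nabla\log w_y(x)=y-\E[Y|X=x]$, the cost is at most $\E|Y|^2$. We have
\[
0\le\MI(X;Y)\le\E\log w_Y(X)=-\tfrac12\E|X-Y|^2-\E\log p(X).
\]
As $-\log p$ grows at most quadratically, $Y$ is square integrable. Using $|b|^2\ge\frac12\ip bY-\frac1{16}|Y|^2$ with $b=\E[X|Y]$, we get
\begin{equation}\label{eq:phi}
R_{1/2}(\rho)\ge\tfrac12\E\ip XY-\tfrac1{16}\E|Y|^2-\tfrac12\E\log w_Y(X)=\tfrac3{16}\E|Y|^2+\tfrac12\int\Phi\,d\rho .
\end{equation}
When $\rho=\mu$, the law of $Y$ is $\Xi$, and $\int\Phi\,d\mu\ge0$ by comparison of $\Xi$ with $\delta_0$. So there is a point $y_0$ of equality with $|y_0|^2\le6R_{1/2}(\mu)$. Put $\mu^*=w_{y_0}\mu$. For any $\rho$,
\[
D(\rho|\mu^*)=D(\rho|\mu)+\int\Phi\,d\rho-\ip{\E X}{y_0}+\tfrac12|y_0|^2 .
\]
We conclude by \eqref{eq:phi} and $|\E X|^2\le R_{1/2}(\rho)$.
\end{proof}

\begin{corollary}\label{cor:transport}
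If $\mu$ is a log-concave probability measure, then for all $\rho$ and $a>0$,
\[
W_2^2(\rho,\mu)\le cL^3\big(a^2D(\rho|\mu)+R_a(\rho)+R_a(\mu)\big).
\]
\end{corollary}

\begin{proof}
Take $\mu^*$ from Lemma~\ref{lem:split} at scale $2a$. Bound $W_2(\rho,\mu^*)$ and $W_2(\mu,\mu^*)$ by Theorem~\ref{thm:lsi}, and use the triangle inequality.
\end{proof}

\section{The isoperimetric profile of a convex body}\label{sec:profile}

Let $d_\mu(\kappa)$ be the number of eigenvalues of the covariance of $\mu$ that exceed $\kappa^2$. We first localize a density until this number becomes large compared with the scale.

\begin{lemma}\label{lem:descent}
Let $\rho_0$ be admissible, with $J(\rho_0|m_C)\le h^2$ and $h>0$. There are $a>0$ and a smooth positive log-concave function $w$ with the following properties. If $\mu$ and $\rho$ are the probability measures proportional to $w\,m_C$ and $w\rho_0$, and $k=L^{12}a^2h^2$, then
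\begin{enumerate}
\item $\mu$ is $a$-subgaussian and $\frac14\le k<d_\mu(a/L^2)+1$;
\item $D(\rho|\mu)\le ck$ and $W_2^2(\rho,\mu)\le cL^{-6}a^2k$;
\item $a^2J(\rho|m_C)\le cLk$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider any pair $(a,w)$ such that $\mu$ is $a$-subgaussian and $J(\rho|\mu)\le3h^2$. Then (ii) holds by Theorem~\ref{thm:lsi}. Suppose in addition that
\begin{equation}\label{eq:continue}
d_\mu(a/L^2)+1\le k .
\end{equation}
Place the origin at the barycenter of $\mu$. Its covariance is at most $a^2\mathrm{Id}$, so Lemma~\ref{lem:R}(v) with $\kappa=a/L^2$ gives $R_{a/8}(\mu)\le ca^2k$. Then $R_{a/4}(\rho)\le ca^2k$ by Lemma~\ref{lem:R}(ii). Hence the observation given by Lemma~\ref{lem:split} for $\mu$ at scale $a/2$ has
\[
\mathrm{cost}(\rho)\le c_1k/a^2=c_1L^{12}h^2,
\]
where we may take $c_1\ge1$. Define
\[
\Pi(w)=\frac{J(\rho|\mu)}{h^2}+\frac{J(\rho|m_C)}{c_1L^{13}h^2}.
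\]
By \eqref{eq:obs}, there is $y$ such that $w_y\mu$ is $(a/2)$-subgaussian and $\Pi(w\,w_y)\le\Pi(w)+1/L$.

We start with $a=\sqrt N/h$ and the observation $X+aG$ of $X\sim\rho_0$, which costs $h^2$. By \eqref{eq:obs}, some weight $w=e^{-|x-y|^2/(2a^2)}$ has $\Pi(w)\le2$. The corresponding $\mu$ is $a$-subgaussian, because by the Brascamp--Lieb inequality all its exponential tilts have covariance at most $a^2\mathrm{Id}$. As long as \eqref{eq:continue} holds, we pass from $(a,w)$ to $(a/2,w\,w_y)$. The number $k$ starts at $L^{12}N$, each step divides it by $4$, and a step requires $k\ge1$. So there are at most $1+\log_4(L^{12}N)\le L$ steps. Thus $\Pi\le3$ throughout, which justifies each step and gives (iii). When the process stops, (i) holds.
\end{proof}

We have no control on the shape of the weight $w$. The next lemma allows us to replace it by a Gaussian weight that depends on few coordinates. For a symmetric matrix $Q$ we write $Q(x)=\ip{Qx}{x}$.

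\begin{lemma}\label{lem:quad}
Let $m$ be the product of $m_C$ and a smooth positive log-concave function. Let $\rho$ be admissible, let $b>0$, and put
\[
\delta=1+R_b(\rho)/b^2+L^5b^2J(\rho|m).
\]
There is a matrix $0\le Q\le b^{-2}\mathrm{Id}$ such that $e^{-Q(x)/2}m$ is finite and its normalization $\nu$ satisfies
\[
D(\rho|\nu)+\rank Q+\int Q(x)\,d\rho\le c\,\delta .
\]
\end{lemma}

\begin{proof}
Let $\kappa=c_2b$, where $c_2\ge2$ is fixed below. Let $Q$ maximize the upper semicontinuous function
\[
-\log\int e^{-Q(x)/2}dm-\frac{\kappa^2}2\tr Q\qquad\text{on }\{0\le Q\le\kappa^{-2}\mathrm{Id}\}.
\]
The integral is finite at the maximizer. It stays finite when $Q$ is replaced by $Q/2$, since the recession cone of the convex exponent does not change. So we may differentiate along segments. If $M=\int xx^Td\nu$, we find that $Q$ maximizes the linear function $Q'\mapsto\tr Q'(M-\kappa^2\mathrm{Id})$ on the same set. Therefore
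\[
\tr Q(M-\kappa^2\mathrm{Id})=\kappa^{-2}\tr(M-\kappa^2\mathrm{Id})_+=:\tau,
\]
and the range of $Q$ lies in the span $V_1$ of the eigenvectors of $M$ with eigenvalue at least $\kappa^2$.

Let $M_\rho=\int xx^Td\rho$. By Lemma~\ref{lem:R}(iv) and $\kappa^2\ge4b^2$,
\begin{equation}\label{eq:Mrho}
\tr Q(M_\rho-\kappa^2\mathrm{Id})\le\kappa^{-2}\tr(M_\rho-\kappa^2\mathrm{Id})_+\le2R_b(\rho)/\kappa^2\le\delta .
\end{equation}
Put $D=D(\rho|\nu)$, which is finite. We have $D=D(\rho|m)-D(\nu|m)+\frac12\tr Q(M_\rho-M)$, so \eqref{eq:hwi} gives
\[
D+\tau/2\le W_2(\rho,\nu)\sqrt{J(\rho|m)}+\delta .
\]
Corollary~\ref{cor:transport} at scale $c_0L\kappa$ and Lemma~\ref{lem:R}(v) give $W_2^2(\rho,\nu)\le cL^5b^2(D+\tau+\delta)$. Hence $D+\tau\le c\sqrt{\delta(D+\tau+\delta)}$, and so $D\le c\delta$.

To bound the rank, let $V_2$ be the subspace of $V_1$ orthogonal to the barycenter of $\nu$. Let $P$ be the projection onto $V_2$, and $d=\dim V_2\ge\rank Q-1$. The marginal of $\nu$ on $V_2$ has covariance at least $\kappa^2\mathrm{Id}$, so its density is at most $(c_3/\kappa)^d$ by Theorem~\ref{thm:known}(ii). Comparison with a Gaussian shows that the marginal density $g$ of $\rho$ satisfies
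\[
\int g\log g\ge-d\log(b\sqrt{2\pi})-\frac1{2b^2}\int|Px|^2d\rho\ge-d\log(b\sqrt{2\pi})-\frac{3d}2-\delta,
\]
where we used Lemma~\ref{lem:R}(iv). Relative entropy decreases under projection, so
\[
D\ge d\log\frac{c_2}{c_3\sqrt{2\pi}}-\frac{3d}2-\delta\ge d-\delta
\]
if $c_2$ is large in terms of $c_3$. Thus $\rank Q\le c\delta$. Finally, $\int Q(x)\,d\rho\le\rank Q+\delta$ by \eqref{eq:Mrho}.
\end{proof}

\begin{lemma}\label{lem:tube}
Let $0\le Q\le s^{-2}\mathrm{Id}$, and let $\nu=Z^{-1}e^{-Q(x)/2}m_C$ be a probability measure. Suppose that $\delta\ge1$, that $\rho$ is admissible, and that
\[
D(\rho|\nu)+\rank Q+\int Q(x)\,d\rho\le\delta .
\]
Then $\tub_C(v)\le c\sqrt\delta\,v/s$ whenever $\exp\big(14\delta-D(\rho|m_C)\big)\le v<|C|$.
\end{lemma}

\begin{proof}
Let $E_1=C\cap\{Q(x)\le2\delta\}$ and $E_2=C\cap\{Q(x)\le25\delta\}$. We have $\rho(E_1)\ge1/2$. The inequality $\rho(E_1)\log(1/\nu(E_1))\le D(\rho|\nu)+\log2$ then gives $\nu(E_1)\ge e^{-4\delta}$. Hence
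\[
|E_1|\ge Ze^{-4\delta},\qquad|E_2|\le Ze^{13\delta},\qquad\log Z\le D(\rho|\nu)-D(\rho|m_C)\le\delta-D(\rho|m_C).
\]
Let $V$ be a subspace of dimension $d\in[1,\delta]$ that contains the range of $Q$, and let $P$ be the projection onto it. Put $r=s\sqrt\delta$, $S=\{z\in V:Q(z)\le9\delta\}$ and $T_t(z)=\{x:|Px-z|\le t\}$. The seminorm $\sqrt{Q(x)}$ is at most $|Px|/s$. So $S$ contains every $z\in V$ within distance $r$ of $P(E_1)$, and $T_{2r}(z)\cap C\subset E_2$ for $z\in S$. By Fubini's theorem, with $\omega_d$ the volume of the unit ball of $V$,
\[
\int_S|T_r(z)\cap C|\,dz\ge\omega_dr^d|E_1|,\qquad\int_S|T_{2r}(z)\cap C|\,dz\le\omega_d(2r)^d|E_2| .
\]
So some $z\in S$ has $0<|T_{2r}(z)\cap C|\le e^{18\delta}|T_r(z)\cap C|$. Since $|T_{2r}(z)\cap C|\le|E_2|$, Lemma~\ref{lem:doubling} applies.
\end{proof}

\begin{theorem}\label{thm:main}
There is a universal constant $c$ such that, for every convex body $C\subset\rr^{n+1}$, $n\ge1$, bounded or not, and every finite $v$ with $0<v\le|C|/2$,
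\[
I_C(v)\le\tub_C(v)\le c\,\log^{17}(n+1)\,I_C(v).
\]
\end{theorem}

\begin{proof}
Only the second inequality needs proof. We claim that there is a universal $c_4\ge1$ with the following property. If $\rho_0$ is admissible, $|\{\rho_0>0\}|\le v_0$ and $J(\rho_0|m_C)\le h^2$ with $h>0$, then
\begin{equation}\label{eq:claim}
\tub_C(v)\le cL^{17}hv\qquad\text{whenever }c_4v_0\le v<|C| .
\end{equation}
This suffices. Indeed, take $v_0=v/c_4$ and $\eps>0$. By Lemma~\ref{lem:mono} there is a set of volume $v_0/2$ and perimeter at most $I_C(v)+\eps$. Lemma~\ref{lem:ledoux} then provides $\rho_0$ with $h=c\,(I_C(v)+\eps)/v$, and we let $\eps\to0$.

To prove the claim, take $a,k,\mu,\rho$ from Lemma~\ref{lem:descent}. Place the origin at the barycenter of $\mu$, let $X\sim\rho$, and put
\[
\kappa=a/L^6,\qquad s=a/L^7 .
\]

\emph{Step 1: the long directions.} We choose $b\ge s$ and a subspace $V$, of dimension $d\ge0$ and with orthogonal projection $P$, such that the covariance of $\mu$ is at least $\kappa^2$ on $V$ and
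\begin{equation}\label{eq:choice}
\begin{gathered}
k\le d+1\le cL^8k,\qquad L^5b^2J(\rho|m_C)\le c\,(d+1),\\
R_{b/L}(X-PX)\le c\,b^2(d+1).
\end{gathered}
\end{equation}

Suppose first that $d_\mu(\kappa)\le L^8k$. Let $V$ be spanned by all the eigenvectors of the covariance with eigenvalue larger than $\kappa^2$, and let $b=a/L^3$. The first line of \eqref{eq:choice} follows from Lemma~\ref{lem:descent}(i) and (iii). The projection of $\mu$ to $V^\perp$ has second moment matrix at most $\kappa^2\mathrm{Id}$, and $b/L\ge2c_0L\kappa$. So Lemma~\ref{lem:R}(v) and (ii) give
\[
R_{b/L}(X-PX)\le c\kappa^2+2W_2^2(\rho,\mu)\le c\,b^2(1+k).
\]

Suppose now that $d_\mu(\kappa)>L^8k$. Let $V$ be spanned by $d=\lceil L^8k\rceil$ of those eigenvectors, and let $b=2La$. The first line of \eqref{eq:choice} again follows from Lemma~\ref{lem:descent}. Since $\mu$ is $a$-subgaussian, Lemma~\ref{lem:R}(i) and (ii) give $R_{2a}(X-PX)\le2W_2^2(\rho,\mu)$, which implies the second line.

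\emph{Step 2: localization in $V$.} Let $Y=PX+sG$, with $G$ standard Gaussian in $V$. Let $\rho_y$ be the conditional laws of $X$, and put
\[
m_y=e^{-|Px-y|^2/(2s^2)}m_C .
\]
If $d=0$, this means that $Y=0$, $\rho_y=\rho$ and $m_y=m_C$. Let $\delta_y$ be the number $\delta$ of Lemma~\ref{lem:quad} for $\rho_y$, $m_y$ and $b$, computed with the origin moved to $y$.

We have $\E|PX|^2\le2a^2d+2W_2^2(\rho,\mu)\le ca^2(d+1)$, so $\MI(X;Y)\le cd\log L$ by \eqref{eq:cap}. Also $X-Y=(X-PX)-sG$. By Lemma~\ref{lem:R}(ii) and (iii), the mean of $R_b$ over the conditional laws of $X-Y$ is at most
\[
2R_{b/L}(X-PX)+4(b/L)^2\MI(X;Y)+2s^2d\le c\,b^2(d+1).
\]
By \eqref{eq:obs}, $\E J(\rho_Y|m_Y)=J(\rho|m_C)$. Hence \eqref{eq:choice} gives $\E\,\delta_Y\le c\,(d+1)$.

We next show that the localization raises the entropy. Let $p$ be the density of $Y$ on $V$, and let $p_\mu$ be the density that $Y$ would have if $X$ had law $\mu$. By Theorem~\ref{thm:known}(ii), $p_\mu\le(c/\kappa)^d$. Bayes' formula gives
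\[
\log\rho_Y(X)=\log\rho(X)-d\log(s\sqrt{2\pi})-|G|^2/2-\log p(Y).
\]
Since $\kappa/s=L$, it follows that
\begin{equation}\label{eq:gain}
D(\rho_y|m_C)\ge-\log v_0+d\log(L/c)-e_y,
\end{equation}
where
\[
e_y=\E\Big[\log_+\frac1{v_0\rho(X)}+|G|^2+\log_+\frac{p(Y)}{p_\mu(Y)}\ \Big|\ Y=y\Big].
\]
The first term has mean at most $1$, because $|\{\rho>0\}|\le v_0$ and $t\log(1/t)\le1$. The second has mean $d$. The third has mean at most $D(\rho|\mu)+1\le ck+1$, by the same elementary inequality and data processing. Since $\delta_y$ and $e_y$ are non-negative, we can fix $y$ with
\[
\delta_y+e_y\le c\,(d+1).
\]

\emph{Step 3: the tube.} Move the origin to $y$. Lemma~\ref{lem:quad}, applied to $\rho_y$ and $m_y$, gives a matrix $Q$ and a probability measure $\nu$. This measure is proportional to $e^{-Q_1(x)/2}m_C$, where $Q_1=Q+s^{-2}P\le2s^{-2}\mathrm{Id}$. Moreover
\[
D(\rho_y|\nu)+\rank Q_1+\int Q_1(x)\,d\rho_y\le c\,\delta_y+d+e_y\le c\,(d+1).
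\]
By Lemma~\ref{lem:tube} and \eqref{eq:gain}, we have $\tub_C(v)\le c\sqrt{d+1}\,v/s$ whenever
\[
v_0\exp\big(c_5(d+1)-d\log L\big)\le v<|C| .
\]
If $L_0\ge e^{c_5}$, the left side is at most $c_4v_0$ with $c_4=e^{c_5}$. Finally,
\[
\frac{\sqrt{d+1}}s\le\frac{cL^4\sqrt k\,L^7}a=cL^{17}h .
\]
This proves \eqref{eq:claim}.
\end{proof}

\begin{remark}
Half-spaces alone would not do in Theorem~\ref{thm:main}. In a ball, a hyperplane that cuts off a small volume $v$ has area of order $v^{n/(n+2)}$, which is much larger than $v^{n/(n+1)}$. We have not tried to optimize the exponent $17$, and we do not know whether the logarithmic factor can be removed. Besides Theorem~\ref{thm:lsi}, logarithms enter through Lemma~\ref{lem:R}(v) and through the number of steps in Lemma~\ref{lem:descent}.
\end{remark}

Half-spaces do suffice if, instead of perimeter, one asks how far a set of given measure can be from the bulk. For a centered log-concave probability measure $\mu$, such as the uniform measure on a bounded convex body with barycenter at the origin, put
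\[
\sigma_p=\sup_{|\theta|=1}\Big(\int|\ip x\theta|^p\,d\mu\Big)^{1/p}.
\]
We use the standard inequality $\sigma_{q}\le c\,(q/p)\,\sigma_p$ for $q\ge p\ge2$; see \cite{lw}.

\begin{theorem}\label{thm:conc}
Let $\mu$ be a centered log-concave probability measure on $\rr^{n+1}$, $n\ge1$. For every $1$-Lipschitz function $f$ and every $p\ge2$,
\[
\mu\Big\{f\ge\int f\,d\mu+c\,\log^6(n+1)\,\sigma_p\Big\}\le e^{-p}.
\]
\end{theorem}

\begin{proof}
Let $q=p+L$. Expanding the exponential gives $\int\exp\big(q|\ip x\theta|/(c\sigma_q)\big)d\mu\le e^{2q}$ for unit vectors $\theta$. Hence
\begin{equation}\label{eq:barq}
\Big|\int x\,d\nu\Big|\le c\,\sigma_q\big(1+D(\nu|\mu)/q\big)\qquad\text{for all }\nu .
\end{equation}
If $P$ is a projection of rank $j\le q+1$, a $\frac12$-net of the unit sphere of its range gives $\int|Px|^qd\mu\le2^q5^j\sigma_q^q$. So any $j\le q+1$ eigenvalues of the covariance have sum at most $c\sigma_q^2$. By Lemma~\ref{lem:R}(v) with $\kappa^2=c\sigma_q^2/q$, we get $R_{a_0}(\mu)\le c\sigma_q^2$ for some $a_0\le cL\sigma_q/\sqrt q$.

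Suppose that $\rho\le\frac34e^q\mu$, and let $W=W_2(\rho,\mu)$. Condition an optimal coupling of $\rho$ and $\mu$ on the event that the two points are within distance $2W$, which has probability at least $3/4$. Call the resulting pair $(X,X')$. The law $\rho'$ of $X$ is at most $\frac43\rho$, and $R_{a_0}(X')\le cL^2\sigma_q^2$ by Lemma~\ref{lem:R}(iii).

Let $\lambda\ge L$. Let $Z$ be coupled with $X$ and conditionally independent of $X'$ given $X$, and put $\iota_z=D(\rho'_z|\rho')$. If $\iota_z\le\lambda q$, then $|\E[X|Z=z]|\le c\lambda\sigma_q$ by \eqref{eq:barq}. Otherwise
\[
|\E[X|Z=z]|^2\le2\,|\E[X'|Z=z]|^2+8W^2\iota_z/(\lambda q).
\]
Since $\E\,\iota_Z=\MI(X;Z)$, averaging gives $R_a(\rho')\le c\lambda^2\sigma_q^2$ for $a^2=2a_0^2+4W^2/(\lambda q)$. By Corollary~\ref{cor:transport}, with $\lambda$ a large universal multiple of $L^3$,
\[
W_2^2(\rho',\mu)\le cL^3\big(W^2/\lambda+\lambda^2\sigma_q^2\big)\le W^2/4+cL^9\sigma_q^2 .
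\]

Now suppose that $A=\{f\ge\int f\,d\mu+r\}$ has measure larger than $e^{-p}$. Start with $\mu$ conditioned on $A$, for which $W^2\le cN\sigma_p^2$ by H\"older's inequality, and repeat the above step $\lfloor L\rfloor$ times. This is allowed because $e^p(4/3)^L\le e^q$. We obtain a probability measure $\rho$ on $A$ with $W_2^2(\rho,\mu)\le cL^9\sigma_q^2\le cL^{11}\sigma_p^2$. Since $r\le\int f\,d\rho-\int f\,d\mu\le W_2(\rho,\mu)$, the result follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ags} L.~Ambrosio, N.~Gigli and G.~Savar\'e, \emph{Gradient flows in metric spaces and in the space of probability measures}, 2nd ed., Birkh\"auser, 2008.

\bibitem{ags2} L.~Ambrosio, N.~Gigli and G.~Savar\'e, Metric measure spaces with Riemannian Ricci curvature bounded from below, \emph{Duke Math. J.} 163 (2014).

\bibitem{bgl} D.~Bakry, I.~Gentil and M.~Ledoux, \emph{Analysis and geometry of Markov diffusion operators}, Springer, 2014.

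\bibitem{berger} T.~Berger, \emph{Rate distortion theory}, Prentice-Hall, 1971.

\bibitem{bizeul} P.~Bizeul, On the log-Sobolev constant of log-concave measures, arXiv preprint, 2023.

\bibitem{chen} Y.~Chen, An almost constant lower bound of the isoperimetric coefficient in the KLS conjecture, \emph{Geom. Funct. Anal.} 31 (2021).

\bibitem{ce} D.~Cordero-Erausquin, Some applications of mass transport to Gaussian-type inequalities, \emph{Arch. Ration. Mech. Anal.} 161 (2002).

\bibitem{eldan} R.~Eldan, Thin shell implies spectral gap up to polylog via a stochastic localization scheme, \emph{Geom. Funct. Anal.} 23 (2013).

\bibitem{eldan2} R.~Eldan, Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation, \emph{Probab. Theory Related Fields} 176 (2020).

\bibitem{gsv} D.~Guo, S.~Shamai and S.~Verd\'u, Mutual information and minimum mean-square error in Gaussian channels, \emph{IEEE Trans. Inform. Theory} 51 (2005).

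\bibitem{kls} R.~Kannan, L.~Lov\'asz and M.~Simonovits, Isoperimetric problems for convex bodies and a localization lemma, \emph{Discrete Comput. Geom.} 13 (1995).

\bibitem{klartag} B.~Klartag, Logarithmic bounds for isoperimetry and slices of convex sets, \emph{Ars Inven. Anal.} (2023).

\bibitem{kl22} B.~Klartag and J.~Lehec, Bourgain's slicing problem and KLS isoperimetry up to polylog, \emph{Geom. Funct. Anal.} 32 (2022).

\bibitem{kl25} B.~Klartag and J.~Lehec, Affirmative resolution of Bourgain's slicing problem using Guan's bound, \emph{Geom. Funct. Anal.} 35 (2025).

\bibitem{kuwert} E.~Kuwert, Note on the isoperimetric profile of a convex body, in \emph{Geometric analysis and nonlinear partial differential equations}, Springer, 2003.

\bibitem{lw} R.~Lata{\l}a and J.~O. Wojtaszczyk, On the infimum convolution inequality, \emph{Studia Math.} 189 (2008).

\bibitem{ledoux} M.~Ledoux, A simple analytic proof of an inequality by P.~Buser, \emph{Proc. Amer. Math. Soc.} 121 (1994).

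\bibitem{lv} Y.~T. Lee and S.~Vempala, Eldan's stochastic localization and the KLS conjecture: isoperimetry, concentration and mixing, \emph{Ann. of Math.} 199 (2024).

\bibitem{lrv} G.~P. Leonardi, M.~Ritor\'e and E.~Vernadakis, Isoperimetric inequalities in unbounded convex bodies, \emph{Mem. Amer. Math. Soc.} 276 (2022).

\bibitem{lindsay} B.~G. Lindsay, The geometry of mixture likelihoods: a general theory, \emph{Ann. Statist.} 11 (1983).

\bibitem{milman} E.~Milman, On the role of convexity in isoperimetry, spectral gap and concentration, \emph{Invent. Math.} 177 (2009).

\bibitem{oa-lsi} OpenAI, A dimension-free logarithmic Sobolev inequality for subgaussian log-concave measures, preprint, 2026 (cited from memory).

\bibitem{oa-torus} OpenAI, The isoperimetric conjecture for the cubic flat three-torus, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{ov} F.~Otto and C.~Villani, Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality, \emph{J. Funct. Anal.} 173 (2000).

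\bibitem{pr} R.~Pedrosa and M.~Ritor\'e, Isoperimetric domains in the Riemannian product of a circle with a simply connected space form and applications to free boundary problems, \emph{Indiana Univ. Math. J.} 48 (1999).

\bibitem{rv} M.~Ritor\'e and E.~Vernadakis, Isoperimetric inequalities in convex cylinders and cylindrically bounded convex bodies, \emph{Calc. Var. Partial Differential Equations} 54 (2015).

\bibitem{rv2} M.~Ritor\'e and E.~Vernadakis, Large isoperimetric regions in the product of a compact manifold with Euclidean space, \emph{Adv. Math.} 306 (2017).

\bibitem{sodin} S.~Sodin, An isoperimetric inequality on the $\ell_p$ balls, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 44 (2008).

\end{thebibliography}

\end{document}
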